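\documentclass[11pt,a4paper]{article}
\usepackage[margin=23mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Res}{\mathop{\mathrm{Res}}\nolimits}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfy}{\mathsf y}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\CP}{\mathbb{C}P^1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
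\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lag}{\mathscr L}
\renewcommand{\d}{\mathrm d}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{The unifying Lagrangian 1-form on arbitrary symplectic leaves\\
\large -- Lax equations without stability and completeness of Hitchin's hierarchy --}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unifying Lagrangian $1$-form of Caudrelier, Harland, Singh and Vicedo for a connected reductive group, a compact Riemann surface of any genus, and poles of any order with polar parts in any coadjoint orbits. Without assuming stability, we show that its Euler--Lagrange equations are Lax equations, solve them for all times, and determine when the zero-curvature equations hold. We then ask whether the hierarchy is complete. For simple poles with arbitrary residues, and for a large class of irregular poles, every level set of the Hamiltonians is Lagrangian. For general polar parts completeness is false: it fails for a double pole in $\mathfrak{sl}_6$. We give a local formula for the number of missing Hamiltonians and prove that non-commutative integrability holds on every leaf. In genus $0$ it follows that the Gaudin and Mishchenko--Fomenko systems with any regular shift are complete on all coadjoint orbits. This also gives a proof of Elashvili's index conjecture which uses no classification.
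\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and summary of main results}

A Lagrangian $1$-form \cite{LN,CH} encodes a family of commuting flows in one variational problem. For Hitchin's system \cite{H}, such a $1$-form was obtained by Caudrelier, Harland, Singh and Vicedo \cite{CHSV} from a multiform version of the $3$d mixed BF theory of \cite{VW}. Their \emph{unifying action} depends on a transition function $\gamma$, a Lax matrix $L$ and coadjoint orbit variables at the marked points. The main theorem about it, \cite[Theorem 4.3]{CHSV}, says that its Euler--Lagrange equations are Lax equations $\partial_{t^i}L=[M_i,L]$, in which the $M_i$ are unique and have zero curvature. It is proved for simple poles, and for Higgs bundles which are \emph{stable} in the sense of having no non-zero infinitesimal automorphism.

This leaves two questions. The first is what remains true when these assumptions are dropped. The second is whether the action describes a \emph{complete} hierarchy, that is, whether the number of independent flows is half the dimension of the phase space. This count is made in \cite{CHSV} only when there are no marked points.

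The second question has a long history. Completeness without marked points is due to Hitchin and Faltings \cite{H,Fa}. With poles, Markman and Bottacin \cite{Ma,Bot} proved it for $GL_m$ on the generic symplectic leaves, which does not decide it on any given leaf. Baraglia, Kamgarpour and Varma \cite{BKV} proved it for cotangent bundles of moduli of parahoric torsors, for simple simply connected groups in genus at least two. For Higgs vector bundles and arbitrary adjoint orbits, Lee and Lee \cite{LL} have recently studied partial compactifications of the leaves to algebraically completely integrable systems. We do not address properness here.

The question was delicate even in genus $0$. The Mishchenko--Fomenko system \cite{MF} with regular shift $a$ is the case of one simple and one double pole. Panyushev and Yakimova \cite{PY} proved that it is complete on regular and on semisimple orbits, and on all orbits when $a$ is generic. The latter result relies on Elashvili's conjecture $\ind\g_x=\rk\g$, which was established by case analysis and computer calculation \cite{Y,dG,CM}.

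\medskip

In this paper $G$ is any connected complex reductive group, the genus is arbitrary, and the polar parts of $L$ lie in arbitrary orbits and have arbitrary order. Our results are as follows.
\begin{enumerate}
\item \emph{Stability can be removed.} The Euler--Lagrange equations are always equivalent to Lax equations (Theorem \ref{thm:Lax}). Every initial condition has a solution for all complex times with flat $M_i$ (Theorem \ref{thm:global}). Along a given solution, the $M_i$ can be chosen smooth and flat if and only if the dimension of the automorphism algebra is constant (Theorem \ref{thm:flat}).
\item \emph{The hierarchy is complete for all simple poles}, whatever the residues, and more generally for the \emph{admissible} polar parts of Definition \ref{def:adm}. These include those with regular leading coefficient and all unramified irregular types with arbitrary residue. Every level set of the Hamiltonians is then Lagrangian (Theorems \ref{thm:iso} and \ref{thm:complete}).
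\item \emph{Completeness on every leaf is false} (Proposition \ref{prop:counter}). In general the number of missing Hamiltonians is a sum of local terms at the non-admissible poles, and the hierarchy is integrable in the non-commutative sense on every leaf (Theorem \ref{thm:complete}).
\end{enumerate}
In genus $0$ we deduce that the Mishchenko--Fomenko system is complete on every orbit for every regular shift (Corollary \ref{cor:Gaudin}), and we obtain a uniform proof of Elashvili's conjecture (Corollary \ref{cor:El}).

\medskip

The proofs rest on a decomposition of the symplectic form into a Serre duality pairing and finitely many local pieces, obtained in \S\ref{sec:action} from the standard deformation complex \cite{BR,Ma,Bot}. The local pieces play the role of the Jordan blocks in Bolsinov's completeness criterion \cite{Bol}. The first result is proved in \S\ref{sec:Lax}. There we solve the flows by regluing the bundle, which is a form of the factorisation method \cite{RS}; see also \cite{K,BKV}. In \S\ref{sec:complete} we show that the local pieces vanish along level sets. The idea of proving isotropy by reducing to a Borel subgroup comes from Ginzburg's treatment of the global nilpotent cone \cite{Gi}. We apply it locally, on branched covers, to all level sets and all orbits. Examples are given in \S\ref{sec:examples}, and Appendix \ref{app} contains a regularity argument.

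\section{The unifying action with poles of arbitrary order}\label{sec:action}

In \S\ref{sec:fields} we extend the $1$-form of \cite[Theorem 4.1]{CHSV} to higher-order poles. In \S\ref{sec:omega} we analyse its exterior derivative at an arbitrary field, stable or not.

\subsection{Fields and Lagrangian 1-form}\label{sec:fields}

Let $G$ be a connected complex reductive matrix group, with a nondegenerate invariant symmetric form $\langle~,~\rangle$ on its Lie algebra $\g$. Let $C$ be a compact connected Riemann surface with canonical bundle $K$. Fix a coordinate disc $U_0$ around a point $\sfp$ and put $U_1=C\setminus\{\sfp\}$. We write $\oint$ for $\frac1{2\pi i}$ times the integral over a counter-clockwise circle around $\sfp$ in $U_0$.

Fix distinct points $\sfp_1,\dots,\sfp_N$ outside $\overline{U_0}$, with $N\ge0$. At each of them fix a local coordinate $z$ vanishing there and a \emph{polar part} $\Lambda_\alpha$, that is, a $\g$-valued $1$-form with a pole of order at most $k_\alpha$, taken modulo holomorphic forms. Put $D=\sum_\alpha k_\alpha\sfp_\alpha$.

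A \emph{field} $x=(\gamma,L^0,L^1,(\varphi_\alpha))$ consists of a holomorphic map $\gamma:U_0\cap U_1\to G$, holomorphic $\g$-valued $1$-forms $L^0$ on $U_0$ and $L^1$ on $U_1\setminus\{\sfp_\alpha\}$, and jets $\varphi_\alpha\in G(\CC[z]/z^{k_\alpha})$, such that
\begin{equation}\label{constraints}
L^0=\gamma L^1\gamma^{-1},\qquad L^1-\varphi_\alpha\Lambda_\alpha\varphi_\alpha^{-1}\ \text{ is holomorphic at }\sfp_\alpha .
\end{equation}
We use Grauert's theorem \cite{Gr} that a topologically trivial holomorphic principal bundle on a Stein manifold is holomorphically trivial. It shows that every Higgs bundle with polar parts in the orbits of the $\Lambda_\alpha$ is described by a field. A \emph{gauge transformation} is a pair of holomorphic maps $h_I:U_I\to G$, acting by $\gamma\mapsto h_0\gamma h_1^{-1}$, $L^I\mapsto h_IL^Ih_I^{-1}$ and $\varphi_\alpha\mapsto h_1\varphi_\alpha$.

For $i=1,\dots,n$ choose an unmarked point $\sfq_i\notin\overline{U_0}$, a coordinate $z_i$ vanishing there and a homogeneous invariant polynomial $P_i$ on $\g$. Writing $L^1=L_{z_i}\d z_i$, we set $H_i=P_i(L_{z_i}(\sfq_i))$ and
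\begin{equation}\label{Lag}
\Lag=\theta-H_i\,\d t^i,\qquad
\theta=\oint\langle L^0,\d\gamma\,\gamma^{-1}\rangle-\sum_\alpha\Res_{\sfp_\alpha}\langle\Lambda_\alpha,\varphi_\alpha^{-1}\d\varphi_\alpha\rangle .
\end{equation}
For simple poles this is the $1$-form of \cite{CHSV}, whose $\Lambda_\alpha$ is minus the residue of ours.

The $H_i$ are called \emph{full} if the following holds for each $P$ in a set of homogeneous generators of $\CC[\g]^G$: no non-zero section of $K(D)^{\deg P}$ vanishes at all the $\sfq_i$ with $P_i=P$. Full families exist, and they determine $P(L)$ for every invariant polynomial $P$.

\subsection{Variations and the symplectic form}\label{sec:omega}

Fix a field $x$ and let $E$ be its adjoint bundle, so that $L$ is a section of $E\otimes K(D)$. Introduce the coherent sheaves
\[
\cI=\ker(\ad L)\subset E,\qquad \cF=E\otimes K+[E,L],\qquad \cQ=\cF/[E,L].
\]
The sheaf $\cI$ is a subbundle, of rank $r\ge\rk\g$. The algebra of infinitesimal automorphisms is $\fa_x=H^0(C,\cI)$, and the stability condition of \cite{CHSV} is $\fa_x=0$.

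As in \cite{CHSV}, a \emph{variation} of $x$ is a solution of the linearisation of \eqref{constraints}. Put $\xi=\gamma^{-1}\delta\gamma$, $a^I=\delta L^I$ and $\eta_\alpha=\delta\varphi_\alpha\varphi_\alpha^{-1}$. Regarding all of these as local sections, the conditions are
\begin{equation}\label{lin}
a^1-a^0=[L,\xi],\qquad a^1-[\eta_\alpha,L]\ \text{ is holomorphic at }\sfp_\alpha .
\end{equation}
Let $\omega=\d\theta$. Differentiating $\theta$ and using $\langle L,[\xi,\xi']\rangle=\langle a^1-a^0,\xi'\rangle$ gives
\begin{equation}\label{omega}
\omega(v,v')=\oint\big(\langle a^0,\xi'\rangle-\langle a'^1,\xi\rangle\big)+\sum_\alpha\Res_{\sfp_\alpha}\langle L,[\eta_\alpha,\eta'_\alpha]\rangle .
\end{equation}
The last residue equals both $\Res_{\sfp_\alpha}\langle a'^1,\eta_\alpha\rangle$ and $-\Res_{\sfp_\alpha}\langle a^1,\eta'_\alpha\rangle$. It therefore does not depend on the choice of $\eta_\alpha,\eta_\alpha'$ in \eqref{lin}, and we identify a variation with the triple $v=(\xi,a^0,a^1)$, where $a^I\in\cF(U_I)$.

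\begin{lemma}\label{lem:M}
Let $M^I$ be sections of $E$ over $U_I$. Suppose that they are holomorphic except for poles of $M^1$ at some of the $\sfq_i$, and that $[M^1,L]$ is holomorphic at these poles. Then $v_M=(M^0-M^1,[M^0,L],[M^1,L])$ is a variation, and
\[
\omega(v_M,v')=-\sum_{\sfq\in\{\sfq_i\}}\Res_\sfq\langle a'^1,M^1\rangle .
\]
\end{lemma}
\begin{proof}
The conditions \eqref{lin} hold with $\eta_\alpha=M^1$. We have $\langle[M^0,L],\xi'\rangle=\langle M^0,a'^1-a'^0\rangle$ and $\oint\langle M^0,a'^0\rangle=0$. So \eqref{omega} becomes $\oint\langle a'^1,M^1\rangle+\sum_\alpha\Res_{\sfp_\alpha}\langle a'^1,M^1\rangle$, and the residue theorem gives the result.
\end{proof}

The $v_M$ with $M^1$ holomorphic are the \emph{gauge variations}. Let $T_x$ be the space of variations modulo gauge variations. By Lemma \ref{lem:M}, $\omega$ descends to $T_x$.

We next describe the local pieces of $\omega$. Near any point $\sfy\in C$ write $L=\ell\,\d z$, with $z(\sfy)=0$, and let $\cO$ be the ring of holomorphic germs. By the skew-symmetric Smith normal form, $\g\otimes\cO$ has a basis $u_j,u_j',w_1,\dots,w_r$ in which the only non-zero values of $\langle\ell,[\cdot,\cdot]\rangle$ are
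\begin{equation}\label{smith}
\langle\ell,[u_j,u_j']\rangle=-\langle\ell,[u'_j,u_j]\rangle=z^{e_j},\qquad e_j\in\mathbb Z .
\end{equation}
We call the $e_j$ the \emph{exponents} of $L$ at $\sfy$, and define the \emph{defects}
\[
\epsilon_\sfy(L)=\sum_j\max(e_j,0),\qquad \epsilon(L)=\sum_{\sfy\in C}\epsilon_\sfy(L).
\]
Only finitely many points contribute to the last sum.

Call a local section $a$ of $\cF$ \emph{isospectral} if $a=[m,L]$ with $m$ meromorphic. The classes of isospectral germs at $\sfy$ form the torsion submodule $V_\sfy$ of the stalk $\cQ_\sfy$. For two such germs put
\begin{equation}\label{local}
\Omega(a,a')=\langle L,[m,m']\rangle=\langle a',m\rangle,\qquad
\omega_\sfy(a,a')=\Res_\sfy\big(\langle L,[\eta,\eta']\rangle-\Omega(a,a')\big).
\end{equation}
Here $\eta$ is a holomorphic germ such that $b=a-[\eta,L]$ is holomorphic, and similarly for $\eta'$ and $b'$. At an unmarked point we take $\eta=\eta'=0$.

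\begin{lemma}\label{lem:V}
We have $\omega_\sfy(a,a')=-\Res_\sfy\Omega(b,b')$. This defines a nondegenerate skew form on $V_\sfy$, and $V_\sfy\cong\bigoplus_{e_j>0}(\cO/z^{e_j})^2$ has dimension $2\epsilon_\sfy(L)$.
\end{lemma}
\begin{proof}
Since $b'$ and $\eta$ are holomorphic,
\[
\Res\Omega(b,b')=\Res\langle b',m\rangle=\Res\big(\Omega(a,a')+\langle a,\eta'\rangle\big)=-\omega_\sfy(a,a').
\]
This vanishes if $m$ is holomorphic, so the form descends to $V_\sfy$. Now $V_\sfy$ is the space of holomorphic isospectral germs modulo those lying in $[E,L]$. In the basis dual to that of \eqref{smith}, this quotient is $\bigoplus_{e_j>0}(\cO/z^{e_j})^2$. The form pairs the two copies of $\cO/z^{e_j}$ by $\pm\Res(z^{-e_j}ff'\d z)$, which is nondegenerate.
\end{proof}

\begin{proposition}\label{prop:T}
Let $T'_x\subset T_x$ consist of the classes with $a^0,a^1$ isospectral. There is a subspace $T''_x\subset T'_x$ such that
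\[
T''_x\cong H^1(C,\cI),\qquad T'_x/T''_x\cong\bigoplus_{\sfy}V_\sfy,\qquad T_x/T'_x\cong H^0(C,\cI^*\otimes K).
\]
On $T'_x$ we have $\omega=\sum_\sfy\omega_\sfy$. The form $\omega$ is nondegenerate on $T_x$, the orthogonal of $T'_x$ is $T''_x$, and
\begin{equation}\label{dim}
\tfrac12\dim T_x=h^1(C,\cI)+\epsilon(L).
\end{equation}
\end{proposition}
\begin{proof}
The space $T_x$ is the first hypercohomology of the complex $[\cdot,L]:E\to\cF$, computed with the Stein cover $\{U_0,U_1\}$. Hence there is an exact sequence
\[
0\longrightarrow H^1(C,\cI)\longrightarrow T_x\longrightarrow H^0(C,\cQ)\longrightarrow0,
\]
whose maps are $\xi\mapsto(\xi,0,0)$ and $v\mapsto(a^I\bmod[E,L])$. The map $a\mapsto\langle a,\cdot\rangle|_\cI$ sends $\cQ$ onto $\cI^*\otimes K$, and its kernel is the torsion sheaf $\bigoplus V_\sfy$. This gives the three isomorphisms. For $v=(\xi,0,0)\in T''_x$ we have $\omega(v,v')=-\oint\langle a'^1,\xi\rangle$. Up to sign, this is the Serre pairing between $T''_x$ and $T_x/T'_x$, which is perfect.

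Let $v,v'\in T'_x$ and put $\Omega^I=\Omega(a^I,a'^I)$. If $a^0=[m,L]$ then $a^1=[m-\xi,L]$, so
\[
\Omega^1-\Omega^0=\langle[L,\xi'],m\rangle-\langle a'^1,\xi\rangle=\langle a^0,\xi'\rangle-\langle a'^1,\xi\rangle .
\]
Choose the circle to avoid the poles of $\Omega^I$. Apply the residue theorem to $\Omega^0$ inside it and to $\Omega^1$ outside it. Then \eqref{omega} becomes $\omega=\sum_\sfy\omega_\sfy$. By Lemma \ref{lem:V}, $\omega$ is nondegenerate on $T'_x/T''_x$, and the remaining statements follow.
\end{proof}

\section{Hitchin system in Lax form without stability}\label{sec:Lax}

We derive the Lax equations in \S\ref{sec:EL}. In \S\ref{sec:flat} we solve them and discuss the zero-curvature equations. Together, Theorems \ref{thm:Lax} and \ref{thm:flat} reduce to \cite[Theorem 4.3]{CHSV} when the poles are simple and $\fa_x=0$.

\subsection{Euler--Lagrange equations}\label{sec:EL}

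Let $x(t)$, $t\in\RR^n$, be a smooth family of fields and write $\partial_i=\partial/\partial t^i$. The univariational equations of \cite{CH,CHSV} require the contraction of $\d\Lag=\omega-\d H_j\wedge\d t^j$ with each tangent vector of the graph of $x$ to vanish. Explicitly,
\begin{equation}\label{EL}
\omega(\partial_ix,v)+\delta_vH_i=0\quad\text{for every variation $v$ of $x(t)$},\qquad \partial_iH_j=0 .
\end{equation}
We call the family \emph{critical} if \eqref{EL} holds for all $t$.

\begin{theorem}\label{thm:Lax}
A smooth family of fields is critical if and only if, for every $t$ and $i$, there are $\g$-valued functions $M_i^I$ on $U_I$, holomorphic except for at most a simple pole of $M_i^1$ at $\sfq_i$, such that
\begin{equation}\label{Lax}
\partial_iL^I=[M_i^I,L^I],\qquad \gamma^{-1}\partial_i\gamma=\gamma^{-1}M_i^0\gamma-M_i^1,\qquad \Res_{\sfq_i}M_i^1\d z_i=\nabla P_i(L_{z_i}(\sfq_i)).
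\end{equation}
Each $M_i$ is unique up to adding an element of $\fa_{x(t)}$.
\end{theorem}
\begin{proof}
Choose a meromorphic function $f_i$ on $U_1$ whose only pole is at $\sfq_i$, with polar part $1/z_i$. Put $\tilde M_i^0=0$ and $\tilde M_i^1=f_i\nabla P_i(L_{z_i}(\sfq_i))$. Since $\nabla P_i(Y)$ commutes with $Y$, Lemma \ref{lem:M} applies and gives
\begin{equation}\label{Xi}
\omega(v_{\tilde M_i},v)=-\delta_vH_i .
\end{equation}
The first equation of \eqref{EL} thus says that $\partial_ix-v_{\tilde M_i}$ lies in the kernel of $\omega$. By Proposition \ref{prop:T} this means that it is a gauge variation, which is \eqref{Lax}. The second equation of \eqref{EL} follows from \eqref{Lax} by invariance of $P_j$. The difference of two choices of $M_i$ is a global holomorphic section of $E$ commuting with $L$.
\end{proof}

\subsection{Global solutions and zero curvature}\label{sec:flat}

We say that the $M_i$ are \emph{flat} if $\partial_iM_j^I-\partial_jM_i^I-[M_i^I,M_j^I]=0$ for all $i,j,I$.

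\begin{theorem}\label{thm:global}
Every field $x_0$ is the initial value of a solution $x^\flat(t)$ of \eqref{Lax} which is holomorphic in $t\in\CC^n$ and has holomorphic flat $M_i$.
\end{theorem}
\begin{proof}
Let $(\gamma,L^I,\varphi_\alpha)$ be the components of $x_0$. Near $\sfq_i$ put $\sigma_i=\nabla P_i(L_{z_i})/z_i$, and near each $\sfq\in\{\sfq_i\}$ put $\sigma(t)=\sum_{i:\,\sfq_i=\sfq}t^i\sigma_i$. The element $\nabla P_i(Y)$ is central in the centraliser of $Y$. So the $\sigma_i$ at a given point commute with $L$ and with each other.

Use $e^{\sigma(t)}$ as transition functions on punctured discs around the points $\sfq$. This defines a holomorphic $G$-bundle on $U_1\times\CC^n$. That manifold is Stein and homotopy equivalent to a graph, and $G$ is connected, so the bundle is trivial by Grauert's theorem. Hence there is a holomorphic map $\Psi:(U_1\setminus\{\sfq_i\})\times\CC^n\to G$ such that
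\begin{equation}\label{Psi}
\Psi=h\,e^{\sigma(t)}\ \text{ near each $\sfq$, with $h$ a holomorphic $G$-valued map at $\sfq$.}
\end{equation}
Multiplying on the left by $\Psi(z,0)^{-1}$, we may assume $\Psi(z,0)=1$. Define
\[
x^\flat(t)=\big(\gamma\Psi^{-1},\,L^0,\,\Psi L^1\Psi^{-1},\,(\Psi\varphi_\alpha)\big),\qquad M_i^0=0,\qquad M_i^1=\partial_i\Psi\,\Psi^{-1}.
\]
Near $\sfq$ we have $\Psi L^1\Psi^{-1}=hL^1h^{-1}$, so $x^\flat(t)$ is a field. The function $M_i^1$ is holomorphic away from $\sfq_i$. Near $\sfq_i$ it equals $\partial_ih\,h^{-1}+h\sigma_ih^{-1}$, which has the required residue. The other equations in \eqref{Lax}, and flatness, are immediate.
\end{proof}

\begin{theorem}\label{thm:flat}
For a critical family $x(t)$, $t\in\RR^n$, the following are equivalent.
\begin{itemize}
\item[(i)] The dimension of $\fa_{x(t)}$ is constant.
\item[(ii)] The $M_i$ can be chosen smooth in $t$.
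\item[(iii)] The pair $(\gamma,L)$ is obtained from that of $x^\flat(t)$, where $x^\flat(0)=x(0)$, by a gauge transformation smooth in $t$.
\item[(iv)] The $M_i$ can be chosen smooth and flat.
\end{itemize}
If these hold and $n\ge2$, then every smooth choice of the $M_i$ is flat if and only if $\fa_{x(0)}=0$.
\end{theorem}
\begin{proof}
The implication (i)$\Rightarrow$(ii) is proved in Appendix \ref{app}.

Assume (ii). Define $\Psi^I$ by solving $\frac{\d}{\d\tau}\Psi^I(\tau t)=t^iM^I_i(\tau t)\Psi^I(\tau t)$ along rays, with $\Psi^I(0)=1$. By \eqref{Lax},
\[
L^I(t)=\Psi^IL^I(0)(\Psi^I)^{-1},\qquad \gamma(t)=\Psi^0\gamma(0)(\Psi^1)^{-1}.
\]
Near $\sfq$, the map $\Psi^1e^{-\sigma}$ satisfies along rays a linear equation with coefficient
\[
t^iM_i^1(\tau t)-\sum_{i:\,\sfq_i=\sfq}t^i\,\nabla P_i\big(L_{z_i}(\tau t)\big)/z_i ,
\]
which is holomorphic at $\sfq$. So $\Psi^1$ has the form \eqref{Psi}, and $(h_0,h_1)=(\Psi^0,\Psi^1\Psi^{-1})$ is the gauge transformation required in (iii).

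Assume (iii). Gauge transforming the $M_i$ of Theorem \ref{thm:global} gives (iv), which trivially implies (ii). Moreover, $(u^0,u^1)\mapsto(u^0,\Psi u^1\Psi^{-1})$ is an isomorphism from $\fa_{x(0)}$ to $\fa_{x^\flat(t)}$. Indeed, no pole is created in either direction, because a section commuting with $L$ commutes with $\sigma$. This gives (i).

Under this isomorphism, the smooth choices of $M_i$ for $x^\flat$ are obtained from the flat one by adding arbitrary smooth maps $N_i:\RR^n\to\fa_{x(0)}$. The curvature is then $\partial_iN_j-\partial_jN_i-[N_i,N_j]$. It is non-zero for $N_2=t^1u$ with $u\ne0$ and all other $N_i=0$.
\end{proof}

\begin{remark}
Condition (i) is not automatic. Take $G=SL_2$, $C=\CP$, $\gamma=1$ and three simple poles with residues $\mathsf h+(t^1)^2\mathsf e$, $\mathsf h-(t^1)^2\mathsf e$ and $-2\mathsf h$, where $[\mathsf h,\mathsf e]=2\mathsf e$. The variation of $\langle L,L\rangle$ is a quadratic differential with at most three simple poles, so $\delta H_i=0$ for every variation. The velocity $\partial_1x$ is the gauge variation generated by $\mathsf h/t^1$ when $t^1\neq0$, and it vanishes when $t^1=0$. The family is therefore critical, but $\dim\fa_{x(t)}$ jumps at $t^1=0$.
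\end{remark}

\section{Completeness of the hierarchy}\label{sec:complete}

From now on the $H_i$ are full. We introduce admissible polar parts in \S\ref{sec:adm}, prove in \S\ref{sec:iso} that they give isotropic level sets, and count the independent Hamiltonians in \S\ref{sec:count}.

\subsection{Admissible polar parts}\label{sec:adm}

For a polar part $\Lambda$, possibly zero, define
\[
\fz(\Lambda)=\{u(0):u\in\g\otimes\cO,\ [u,\Lambda]\text{ is holomorphic}\}\subset\g .
\]
If $L=\ell\,\d z$ has polar part $\Lambda$, then $\beta_L(u(0),u'(0))=\langle\ell,[u,u']\rangle|_{z=0}$ is a well-defined skew form on $\fz(\Lambda)$. Evaluating in the basis \eqref{smith} gives
\begin{equation}\label{counts}
\dim\fz(\Lambda)=r+2\,\#\{j:e_j\ge0\},\qquad \dim\ker\beta_L=r+2\,\#\{j:e_j>0\}.
\end{equation}
For fixed $\Lambda$, the form $\beta_L$ is an affine function of the constant term of $\ell$. Let $\ind\Lambda$ be the minimum of $\dim\ker\beta_L$. It is attained on a Zariski open set of constant terms, and $\ind\Lambda\ge\rk\g$. For a simple pole with residue $X$, the space $\fz(\Lambda)$ is the centraliser $\g_X$, and $\ind\Lambda$ is the usual index of this Lie algebra.

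We also recall the standard splitting of a pole. Let $\Lambda$ have order $k$ and leading coefficient $A$, and let $\fl$ be the centraliser of the semisimple part of $A$. As $\ad A$ is invertible on $\fl^\perp$, the map $\fl^\perp\times\fl\to\g$, $(u,Y)\mapsto e^uYe^{-u}$, is biholomorphic near $(0,A)$. Applying its inverse to $z^k\ell$ gives
\begin{equation}\label{split}
L=e^uL'e^{-u},\qquad L'\text{ $\fl$-valued},
\end{equation}
with $u$ holomorphic in $z$ and in any parameters. If $\Lambda$ is already $\fl$-valued, then $u=O(z^k)$ and $L'$ has polar part $\Lambda$.

\begin{definition}\label{def:adm}
The \emph{admissible} polar parts form the smallest class, defined for all reductive $\g$ at once, which is closed under conjugation by holomorphic germs and contains $\Lambda$ in each of the following cases.
\begin{itemize}
\item[(A1)] $\Lambda$ has at most a simple pole.
\item[(A2)] $\dim\fz(\Lambda)=\rk\g$.
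\item[(A3)] $\g$ is an orthogonal sum of two ideals, and both components of $\Lambda$ are admissible.
\item[(A4)] $\Lambda$ takes values in the subalgebra $\fl$ above and is admissible for $\fl$.
\end{itemize}
\end{definition}

Condition (A2) holds if $\g$ is abelian, and also if the leading coefficient is regular. By \eqref{split}, repeated use of (A3) and (A4) proves admissibility unless it arrives at a simple Lie algebra and a pole of order at least two whose leading coefficient is nilpotent and not regular. In particular, every polar part in $\mathfrak{sl}_2$ is admissible. So is every $\d Q+X\d z/z$, where $Q$ is a polynomial in $z^{-1}$ with values in a Cartan subalgebra and $X$ is any element commuting with $Q$.

\subsection{Isotropy of the level sets}\label{sec:iso}

Let $\kappa([m,Y],[m',Y])=\langle Y,[m,m']\rangle$ be the Kostant--Kirillov form on adjoint orbits. Its pullback by $h\mapsto hY_0h^{-1}$ is $-\d\langle Y_0,h^{-1}\d h\rangle$. Fix a Borel subgroup $B$ with Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$. Throughout, $S$ is a connected complex manifold. The next lemma is a restatement of the isotropy in \cite[Theorem 3.3.7]{CG}, and we include the short proof.

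\begin{lemma}\label{lem:Borel}
Let $\lambda\in\mathfrak t$, and let $g:S\to G$ and $\nu:S\to\lambda+\mathfrak n$ be holomorphic. If $Y=g\nu g^{-1}$ takes values in a single orbit, then $Y^*\kappa=-\d\langle\nu,g^{-1}\d g\rangle$.
\end{lemma}
\begin{proof}
It suffices to prove this on a non-empty open set. Locally $\nu=h\nu_0h^{-1}$, with $\nu_0\in\lambda+\mathfrak n$ constant and $h$ holomorphic. Thus
\[
Y^*\kappa=-\d\langle\nu,g^{-1}\d g\rangle-\d\langle\nu_0,h^{-1}\d h\rangle .
\]
On a smaller open set $h$ takes values in one Bruhat cell, so $h=b_1\dot wb_2$ with $\dot w$ constant and $b_1,b_2$ holomorphic maps to $B$. Let $t_1,t_2$ be their torus components. Since $\mathfrak n$ is orthogonal to $\mathfrak b$,
\[
\langle\nu_0,h^{-1}\d h\rangle=\langle\nu,\d b_1b_1^{-1}\rangle+\langle\nu_0,b_2^{-1}\d b_2\rangle=\langle\lambda,t_1^{-1}\d t_1+t_2^{-1}\d t_2\rangle .
\]
This form is closed.
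\end{proof}

Now let $\Delta$ be a disc and let $Y:\Delta\times S\to\g$ be holomorphic. Assume that $P(Y(z,s))$ is independent of $s$ for every invariant polynomial $P$. Only finitely many orbits have given values of the invariants \cite{Ko}, and the boundary of an orbit consists of smaller orbits. Hence, near any point where $\ad Y$ has its maximal rank, $Y(z,\cdot)$ stays in a single orbit for each fixed $z$. So for $s$ outside a proper analytic subset, the $s$-derivatives of $Y$ lie in the image of $\ad Y$ over the meromorphic functions of $z$. For such $s$, the $2$-form $\kappa_z=Y(z,\cdot)^*\kappa$ on $T_sS$ depends meromorphically on $z$.

\begin{lemma}\label{lem:cont}
Let $z_0:S\to\Delta$ be holomorphic. For $s$ in a non-empty open subset of $S$, the form $\kappa_z$ is holomorphic at $z=z_0(s)$. If $z_0=0$ and $Y(0,s)$ is independent of $s$, then $\kappa_z$ moreover vanishes at $z=0$.
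\end{lemma}
\begin{proof}
Take a point of the graph of $z_0$. Over a finite extension of the field of meromorphic germs at that point, $Y$ lies in a Borel subalgebra. So a neighbourhood of the point has a normal finite branched cover carrying a meromorphic map to $G/B$ whose values are Borel subalgebras containing $Y$. As $G/B$ is projective, this map is holomorphic outside a set of codimension two.

Near a general point over the graph, the cover is smooth and has coordinates $(w,s)$ with $z=z_0(s)+w^e$ for some $e\ge1$. There we can write $Y=g\nu g^{-1}$, with $g(w,s)\in G$ and $\nu(w,s)\in\mathfrak b$ holomorphic. The $\mathfrak t$-component of $\nu$ has the same invariants as $Y$. It therefore takes finitely many values for fixed $z$, and is locally constant on the level sets of $z$.

The $2$-form $\chi=-\d\langle\nu,g^{-1}\d g\rangle$ is holomorphic in $(w,s)$. By Lemma \ref{lem:Borel}, $\kappa_z$ is its restriction to a level set of $z$, wherever $w\ne0$ and $\ad Y$ has maximal rank. A vector $v\in T_sS$ lifts to this level set as $v-e^{-1}w^{1-e}\,\d z_0(v)\,\partial_w$. Since $\chi(\partial_w,\partial_w)=0$, we get
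\[
\kappa_z=O(|w|^{1-e})=o(|z-z_0(s)|^{-1}),
\]
so the singularity is removable.

If $z_0=0$, the lift of $v$ is $v$ itself, and $\kappa_z$ tends to $\chi|_{w=0}$ as $z\to0$. If $Y(0,\cdot)$ is constant, Lemma \ref{lem:Borel} applies at $w=0$ and shows that $\chi|_{w=0}=Y(0,\cdot)^*\kappa=0$.
\end{proof}

\begin{lemma}\label{lem:adm}
Let $L(z,s)$ be a holomorphic family of $1$-forms on a punctured disc with a fixed admissible polar part $\Lambda$, and with all $P(L)$ independent of $s$. On a non-empty open subset of $S$ we have $\Res_{z=0}\Omega(\delta L,\delta'L)=0$ for all tangent vectors $\delta,\delta'$.
\end{lemma}
\begin{proof}
The derivatives $\delta L$ are holomorphic, and they are isospectral for general $s$. The residue is minus the local form \eqref{local}. It is unchanged if $L$ is conjugated by a holomorphic germ, even one depending on $s$, as long as the polar part stays constant. Indeed, this changes $\delta L$ by an element of $[E,L]$. We argue by induction along Definition \ref{def:adm}.

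In case (A1) put $Y=z\ell$. Then $\Omega=\kappa_z\,\d z/z$ and $Y(0,s)$ is constant, so Lemma \ref{lem:cont} applies. In case (A2), \eqref{counts} shows that all exponents are negative, so the torsion module in Lemma \ref{lem:V} is zero. In case (A3), $\Omega$ is the sum of the forms for the two ideals.

In case (A4), \eqref{split} allows us to assume that $L$ is $\fl$-valued. The invariants of $\fl$ are integral over those of $\g$, so their values on $L$ are also independent of $s$. As $\ad L$ preserves $\fl$ and $\fl^\perp$, the form $\Omega$ can be computed in $\fl$, and the inductive hypothesis applies.
\end{proof}

\begin{theorem}\label{thm:iso}
Let $x(s)$, $s\in S$, be a holomorphic family of fields on which all the $H_i$ are constant. On a non-empty open subset of $S$, every tangent vector maps into $T'_{x(s)}$, and $\omega_\sfy$ vanishes on these vectors whenever $\sfy$ is unmarked or carries an admissible polar part. In particular, if every $\Lambda_\alpha$ is admissible then $\omega$ pulls back to zero on $S$.
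\end{theorem}
\begin{proof}
By fullness, all $P(L)$ are independent of $s$. Let $Z\subset C\times S$ be the union of the sets $\{\sfp_\alpha\}\times S$ and the locus where $\ad L$ has less than its maximal rank. It is a proper analytic subset. Since $C$ is compact, we may shrink $S$ so that $Z$ is a disjoint union of finitely many graphs of holomorphic maps $S\to C$. The derivatives of $L$ are then isospectral, and $V_\sfy=0$ off $Z$.

Treat the graphs in turn, shrinking $S$ each time. Along an unmarked graph, take $Y=\ell$ in Lemma \ref{lem:cont}. Then $\Omega=\kappa_z\d z$ is holomorphic, so $\omega_\sfy=0$. At an admissible point $\sfp_\alpha$, conjugate $L$ by a holomorphic lift of $\varphi_\alpha(s)^{-1}$. This makes the polar part constant without changing $\omega_{\sfp_\alpha}$, and Lemma \ref{lem:adm} applies. The last statement follows from Proposition \ref{prop:T} and the identity theorem.
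\end{proof}

\subsection{Counting the Hamiltonians}\label{sec:count}

A \emph{chart} is a connected complex manifold $\cN$ with a holomorphic family of fields such that $T_s\cN\to T_{x(s)}$ is bijective for all $s$. By Proposition \ref{prop:T}, $\omega$ is symplectic on $\cN$. Charts are the local pieces of the symplectic leaves in the moduli space of meromorphic Higgs bundles \cite{Ma,Bot}. Working with them means that no particular construction of that space is needed.

\begin{theorem}\label{thm:complete}
Let $\cN$ be a chart of dimension $2d$, and let $\rho$ be the generic rank of $H=(H_1,\dots,H_n)$ on $\cN$.
\begin{itemize}
\item[(a)] The $H_i$ are in involution, and on a dense open subset of $\cN$
\begin{equation}\label{rho}
\rho=d-\sum_{\Lambda_\alpha\ \textup{not admissible}}\epsilon_{\sfp_\alpha}(L).
\end{equation}
\item[(b)] If every $\Lambda_\alpha$ is admissible, then $\rho=d$ and every non-empty level set of $H$ is Lagrangian of pure dimension $d$.
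\item[(c)] For arbitrary $\Lambda_\alpha$, the hierarchy is integrable in the non-commutative sense: it has $2d-\rho$ generically independent first integrals. They can be chosen among the $H_i$ and the gauge-invariant rational functions of finite jets of $L$ at the marked points.
\item[(d)] Suppose that $E\otimes K$ is generated by global sections for at least one member of $\cN$. Then $\rho=d$ if and only if $\ind\Lambda_\alpha=\rk\g$ for all $\alpha$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) We have $\delta_vH_i=\langle a^1_{z_i},\nabla P_i(L_{z_i})\rangle(\sfq_i)$, and $\nabla P_i(L_{z_i})$ is a local section of $\cI$. So $T'_x\subset\ker\d H$. The Hamiltonian vectors therefore lie in $T''_x$, which is isotropic, and the $H_i$ are in involution.

The exponents at $\sfp_\alpha$ are determined by the least orders of vanishing of the minors of $z^{k_\alpha}\ad\ell$. They are thus constant outside a proper analytic subset of $\cN$, and so are $r$ and the rank of $\d H$. Let $\cN^\circ$ be the dense open set where all of these take their generic values. The right-hand side of \eqref{rho} is a constant $\rho'$ on $\cN^\circ$.

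Apply Theorem \ref{thm:iso} to a connected piece of a level set of $H$ in $\cN^\circ$. It gives a point at which $\ker\d H=T'_x$ and $\omega_\sfy$ vanishes on $T'_x$ for every unmarked or admissible $\sfy$. Since $T'_x\to V_\sfy$ is onto and $\omega_\sfy$ is nondegenerate, these $V_\sfy$ are zero. At this point $\rho=\dim T_x/T'_x=d-\epsilon(L)=\rho'$ by \eqref{dim}, which proves \eqref{rho}.

At any point of $\cN^\circ$ we now have $\rho\le\dim T_x/T'_x=d-\epsilon(L)\le\rho'=\rho$. Hence, on all of $\cN^\circ$,
\begin{equation}\label{generic}
\ker\d H=T'_x,\qquad\dim T''_x=\rho,\qquad V_\sfy=0\ \text{ for $\sfy$ unmarked or admissible}.
\end{equation}

(b) By (a), $\rho=d$. Every irreducible component of a level set has dimension at least $2d-\rho=d$, by semicontinuity of the fibre dimension. Its smooth locus is isotropic by Theorem \ref{thm:iso}.

(c) Choose $m\ge0$ bounding the exponents at the marked points on $\cN^\circ$. Let $j(s)$ be the collection of Laurent expansions of $L^1$ at the $\sfp_\alpha$ modulo $z^m$. The connected algebraic group $\mathcal G=\prod_\alpha G(\CC[z]/z^{k_\alpha+m})$ acts on such collections. The Zariski closure $J$ of $\mathcal G\cdot j(\cN)$ is irreducible, because $\mathcal G\times\cN$ is connected.

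By Rosenlicht's theorem \cite{Ro}, finitely many rational invariants $F_l$ separate the orbits in a dense invariant open subset $J^\circ\subset J$. After shrinking $J^\circ$, the common kernel of the $\d F_l$ is the tangent space to the orbit. The set $j^{-1}(J^\circ)$ is non-empty, hence dense. The $F_l\circ j$ are first integrals, since by \eqref{Xi} the flows act at each $\sfp_\alpha$ by holomorphic conjugation.

At a point of $\cN^\circ\cap j^{-1}(J^\circ)$, let $v$ be annihilated by all $\d H_i$ and $\d(F_l\circ j)$. Then $v\in T'_x$ by \eqref{generic}, and $a^1\in[E,L]+z^mE\otimes K$ at each $\sfp_\alpha$. The class of $a^1$ thus lies in $V_{\sfp_\alpha}\cap z^m\cQ_{\sfp_\alpha}=z^mV_{\sfp_\alpha}=0$. The $V_\sfy$ at unmarked points vanish by \eqref{generic}, so $v\in T''_x$. The differentials therefore span a space of dimension $2d-\rho$.

(d) Let $s_0$ be the given member and let $\sfy$ be any point, with polar part $\Lambda$ (zero if $\sfy$ is unmarked). Near $s_0$, choose frames at $\sfy$ in which the polar part of $L(s)$ equals $\Lambda$. Consider the map sending $(u,s)$ to the constant term of $e^uL(s)e^{-u}$, where $u$ is a polynomial of bounded large degree with $[u,\Lambda]$ holomorphic.

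For $c\in H^0(C,E\otimes K)$, the variation $(0,c,c)$ is equivalent to a tangent vector of $\cN$ at $s_0$. So $c=\delta L+[u,L]$ near $\sfy$ for some holomorphic $u$, and $[u,\Lambda]$ is then holomorphic. By global generation, our map is a submersion at $(0,s_0)$. Hence $\dim\ker\beta_L=\ind\Lambda$ for some $s\in\cN^\circ$.

At an unmarked point $\ind\Lambda=\rk\g$, so $r=\rk\g$ on $\cN^\circ$ by \eqref{counts}. At $\sfp_\alpha$, \eqref{counts} then shows that $\epsilon_{\sfp_\alpha}$ vanishes on $\cN^\circ$ if and only if $\ind\Lambda_\alpha=\rk\g$. Now use $\rho=d-\sum_\alpha\epsilon_{\sfp_\alpha}(L)$.
\end{proof}

\section{Examples}\label{sec:examples}

Both examples have $C=\CP$ and $\gamma=1$, so that only the last term of \eqref{omega} is present. The first is complete for all orbits. The second is not complete.

\subsection{Rational Gaudin hierarchy on arbitrary orbits}

\paragraph{Lax matrix:} Fix a regular element $A\in\g$, not necessarily semisimple, distinct points $z_1,\dots,z_N\in\CC$ and arbitrary adjoint orbits $O_1,\dots,O_N$. For $X_\alpha\in O_\alpha$ put
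\[
\ell(z)=A+\sum_\alpha\frac{X_\alpha}{z-z_\alpha}.
\]
The Gaudin Hamiltonians are the coefficients of the rational functions $P(\ell(z))$, with $P$ invariant. They are in involution \cite{FFT}. For $N=1$ and $z_1=0$ they are the Mishchenko--Fomenko Hamiltonians, the coefficients of $P(X+zA)$.

\begin{corollary}\label{cor:Gaudin}
Every non-empty level set of the Gaudin Hamiltonians in $O=\prod_\alpha O_\alpha$ is Lagrangian of pure dimension $\frac12\dim O$. In particular, the Mishchenko--Fomenko system is complete on every orbit, for every regular shift.
\end{corollary}
\begin{proof}
Let $S$ be a small connected submanifold of a level set. In the coordinate $w=1/z$, the polar part of $L=\ell\,\d z$ at infinity is $-(Aw^{-2}+Xw^{-1})\d w$, with $X=\sum_\alpha X_\alpha$. The numbers $\langle X,\nabla P(A)\rangle$ are constant on $S$. By Kostant's theorem \cite{Ko}, the $\nabla P(A)$ span $\g_A$. So $X$ is constant modulo $[\g,A]$, and the polar part is the conjugate of a fixed one by $\exp(w\,u(s))$ for some holomorphic $u:S\to\g$.

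Thus $S$ is a family of fields, with an extra marked point at infinity, whose polar parts satisfy (A1) or (A2). The point at infinity contributes $\Res\langle L,[w\,\delta u,w\,\delta'u]\rangle=0$ to \eqref{omega}, so $\omega$ is the Kostant--Kirillov form of $O$ restricted to $S$. It vanishes by Theorem \ref{thm:iso}. The lower bound on the dimension follows from involutivity.
\end{proof}

\paragraph{Index of centralisers:} That completeness implies the following statement is due to Bolsinov \cite{Bol}. The statement itself is known \cite{Y,dG,CM}, but we are not aware of an earlier proof free of case analysis; compare \cite[\S2]{PY}.

\begin{corollary}\label{cor:El}
For every $X\in\g$ we have $\ind\g_X=\rk\g$.
\end{corollary}
\begin{proof}
Fix a regular $A$. By Corollary \ref{cor:Gaudin} we may move $X$ in its orbit so that the Hamiltonian vectors span a Lagrangian subspace of $[\g,X]$. This subspace is then the common kernel of the differentials of the Hamiltonians.

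Write $\nabla P(X+zA)=\sum_jw_jz^j$, which commutes with $X+zA$. The Hamiltonian vectors are $[w_j,X]=[\sum_{l\ge j}w_lz^{l-j},X+zA]$. So every vector in their span has the form $[m(z),X+zA]$ with $m$ polynomial.

Let $u\in\g_X$ satisfy $\langle A,[u,\g_X]\rangle=0$, so that $[u,A]\in[\g,X]$. Since $z[u,A]=[u,X+zA]$, the vector $[u,A]$ is orthogonal to every $\nabla P(X+zA)$. It therefore lies in the common kernel, and $[u,A]=[m(z),X+zA]$ for some polynomial $m$. Then $u-z\,m(z)$ commutes with $X+zA$.

The polynomial centraliser of $X+zA$ is a free $\CC[z]$-module of rank $\rk\g$, and $u$ is the value at $z=0$ of one of its elements. So such $u$ form a space of dimension at most $\rk\g$, which gives $\ind\g_X\le\rk\g$. The opposite inequality follows from \eqref{counts}.
\end{proof}

\subsection{A leaf on which the hierarchy is not complete}

\paragraph{Polar part:} Let $\g=\mathfrak{sl}_{2m}$ with $m\ge3$ and the trace form. Let $A$ be a traceless diagonal $m\times m$ matrix with distinct entries. In $m\times m$ blocks, put
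\begin{equation}\label{bad}
\Lambda=(\mathsf e+z\mathsf f)\frac{\d z}{z^2},\qquad
\mathsf e=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad \mathsf f=\begin{pmatrix}0&0\\0&A\end{pmatrix}.
\end{equation}

\begin{proposition}\label{prop:counter}
We have $\ind\Lambda\ge m^2-m+1>\rk\g$. On every chart which has $\Lambda$ among its polar parts, and on which $L$ is regular at some point of $C$,
\[
\rho\le d-\tfrac12(m-1)(m-2).
\]
Such charts exist with $C=\CP$ and all members stable.
\end{proposition}
\begin{proof}
For $u=u_0+zu_1+\dots$, the bracket $[u,\Lambda]$ is holomorphic if and only if $[u_0,\mathsf e]=0$ and $[u_1,\mathsf e]+[u_0,\mathsf f]=0$. The first equation gives $u_0=\left(\begin{smallmatrix}X&Y\\0&X\end{smallmatrix}\right)$. With $u_1=\left(\begin{smallmatrix}R_1&R_2\\R_3&R_4\end{smallmatrix}\right)$, the second reads
\[
R_3=0,\qquad [X,A]=0,\qquad R_4-R_1=YA .
\]
So $X$ is traceless and diagonal, $Y$ is arbitrary, and $\dim\fz(\Lambda)=m^2+m-1$.

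When $X=0$ we may take $u=u_0+zu_1$ with $u_1$ block diagonal. For two such elements, $[u,u']$ has zero constant term, a strictly block upper triangular coefficient of $z$, and a block diagonal coefficient of $z^2$. The last two are orthogonal to $\mathsf f$ and $\mathsf e$, respectively. So the $m^2$-dimensional subspace $X=0$ is isotropic for $\beta_L$, for every $L$ with polar part $\Lambda$. Hence
\[
\dim\ker\beta_L\ge2m^2-(m^2+m-1)=m^2-m+1 .
\]
If $L$ is regular somewhere then $r=2m-1$. By \eqref{counts}, at least $\frac12(m-1)(m-2)$ exponents are then positive, and the bound on $\rho$ follows from Theorem \ref{thm:complete}(a).

To construct a chart, place $\Lambda$ at $z=0$ and add three simple poles with residues $X_1,X_2,X_3$. Take $X_1$ regular semisimple, $X_2$ such that $\g_{X_1}\cap\g_{X_2}=0$, and $X_3=-\mathsf f-X_1-X_2$. Let $\mu$ be the sum of the residues, regarded as a map on the product of the four orbits. It is a submersion at this point, because $[\g,X_1]+[\g,X_2]=\g$. The points of $\mu^{-1}(0)$ are fields with $\gamma=1$. Since $H^1(\CP,E)=0$, every variation is equivalent to one with $\xi=0$. So $T_x$ is $\ker\d\mu$ modulo the tangent space to the $G$-orbit. A small slice to this orbit in $\mu^{-1}(0)$ is therefore a chart. Its members have $\fa_x=0$, and $L$ is regular near the pole with residue conjugate to $X_1$.
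\end{proof}

\begin{remark}
For $m=3$ the deficit can also be seen by a direct count. The orbit of $\Lambda$ has dimension $70-(11+17)=42$, so the pole ought to contribute $21$ Hamiltonians. But conjugation by the block matrix $\mathrm{diag}(z,1)$ turns $L$ into a form with a simple pole. The invariant of degree $j$ thus has a pole of order at most $j$, and the pole contributes at most $2+3+4+5+6=20$ Hamiltonians.
\end{remark}

\begin{remark}
Extensions of Elashvili's equality to truncated current algebras, and their reduction to nilpotent leading terms, were studied by Mathevet \cite{Mat}. Proposition \ref{prop:counter} shows that the equality $\ind\Lambda=\rk\g$, valid for all simple poles, fails for double poles.
\end{remark}

\section{Conclusion and outlook}

The unifying action describes Hitchin's hierarchy in Lax form for every reductive group and all polar parts, with no stability assumption. The hierarchy is Liouville integrable for all simple poles and all admissible irregular poles. It is not Liouville integrable in general, but it is always integrable in the non-commutative sense.

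Two problems remain. First, admissibility is a sufficient condition for completeness, while the necessary and sufficient condition of Theorem \ref{thm:complete}(d) needs global generation of $E\otimes K$. We do not know whether $\ind\Lambda_\alpha=\rk\g$ suffices on every leaf. Second, we do not know whether the first integrals of Theorem \ref{thm:complete}(c) always contain $d$ independent ones in involution. If they do, adding the corresponding times to \eqref{Lag} would give a complete Lagrangian $1$-form on every leaf.

\appendix

\section{Smooth choice of the matrices $M_i$}\label{app}

We prove (i)$\Rightarrow$(ii) in Theorem \ref{thm:flat}. The $\tilde M_i$ in the proof of Theorem \ref{thm:Lax} are smooth in $t$. Fix $i$ and write $M_i=\tilde M_i+u$, with $u=(u^0,u^1)$ holomorphic. Then \eqref{Lax} takes the form
\[
\mathcal D_tu:=\big(\gamma^{-1}u^0\gamma-u^1,\ [u^0,L^0]\big)=R(t),
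\]
with $R$ smooth in $t$. The Lax equation on $U_1$ follows from these two by the identity theorem. By Theorem \ref{thm:Lax} there is a solution for every $t$.

Let $W_0\Subset U_0$ be a disc around $\sfp$, and let $W_1$ be the complement in $C$ of a smaller closed disc. Regard $\mathcal D_t$ as a bounded operator, smooth in $t$, between Hilbert spaces of square-integrable holomorphic functions on $W_0\sqcup W_1$ and on $(W_0\cap W_1)\sqcup W_0$. The first component of the equation extends any solution uniquely from the $W_I$ to the $U_I$, preserving smoothness in $t$. In particular, $\ker\mathcal D_t\cong\fa_{x(t)}$.

Choose open sets $W'_I\Subset W_I$ which still cover $C$. On $W_0\setminus W_0'\subset W_1'$, the function $u^0$ is controlled by $u^1$ and $\mathcal D_tu$, and similarly with $0$ and $1$ exchanged. So
\[
\|u\|\le c\big(\|\mathcal D_tu\|+\|u|_{W'_0\sqcup W'_1}\|\big).
\]
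Restriction to $W'_0\sqcup W'_1$ is compact, so $\mathcal D_t$ has closed range.

Fix $t_0$, let $F=(\ker\mathcal D_{t_0})^\perp$, and let $\mathcal E_t$ be the restriction of $\mathcal D_t$ to $F$. For $t$ near $t_0$, the operator $\mathcal E_t$ is bounded below. By (i), $F$ is then a complement to $\ker\mathcal D_t$. So the equation has a unique solution in $F$, namely $(\mathcal E_t^*\mathcal E_t)^{-1}\mathcal E_t^*R(t)$, and this is smooth in $t$. A partition of unity on $\RR^n$ combines these local solutions into a global one. \qed

\end{document}
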